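\documentclass{article}
\usepackage{amsmath,amsthm,amssymb,algorithm,algorithmic,times}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\DeclareMathOperator{\prox}{prox}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Diag}{Diag}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\vol}{vol}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\E}{\mathbb E}
\newcommand{\Ot}{\widetilde O}
\newcommand{\eps}{\varepsilon}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\begin{document}

\title{COSMA: COmplex Step Mirror Algorithm\\[1ex]
\large Semidefinite splitting and online PCA without eigendecompositions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Proximal methods for learning with the trace norm or the max norm need an eigendecomposition, or a long inner Krylov loop, at every iteration. We show that it is enough to multiply a thin factor by a function of the \emph{latest} gradient, provided that the step size is a random complex number. In online PCA this gives the optimal expected regret $O(\sqrt{T\log n})$ on every loss sequence with one matrix--vector product per trial and $O(n)$ memory, which answers a question of Hazan, Kale and Warmuth. For a smooth plus a simple Lipschitz function over the spectrahedron it gives the rate $\Ot(L/k^2+\rho/k)$, and it lowers the number of sequential matrix products from $\Ot(\eps^{-3/2})$ to $\Ot(\eps^{-1})$, or from $\Ot(\eps^{-1})$ to $\Ot(\eps^{-3/4})$ in the smooth case. For max norm matrix completion and the Max-Cut relaxation it gives error $O(\log(nk)/k)$ with $O(\log k)$ sequential products per iteration.
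\end{abstract}

\section{Introduction}

Our aim is to remove the eigendecomposition from first order methods for
\begin{equation}\label{eq:opt}
\min\{F(X):=f(X)+g(X)+h(X)\ :\ X\in\R^{n\times n}\text{ symmetric}\},
\end{equation}
where, with respect to the Frobenius norm,
\begin{itemize}
\item $f$ is convex and has an $L$-Lipschitz gradient;
\item $g$ is convex and $\rho$-Lipschitz, and we can evaluate the map $\prox_g(X,\beta)=\operatorname{argmin}_U\{g(U)+\|X-U\|_F^2/(2\beta)\}$;
\item $h$ is the indicator of the spectrahedron $\Delta_n=\{X\succeq0:\tr X=1\}$.
\end{itemize}
The PRISMA method of Orabona, Argyriou and Srebro \cite{prisma} has error $O(L/k^2+\rho\log k/k)$ after $k$ iterations, but each iteration diagonalizes an $n\times n$ matrix. Its authors name this step as the bottleneck. They also observe that a factored method \cite{lee}, which only multiplies a thin matrix by the gradient, is much faster but comes with no guarantee. The convex methods that avoid the decomposition replace it by a Krylov loop of length about $\eps^{-1/2}$, restarted at every iteration, where $\eps$ is the target error.

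We show that the restarts are unnecessary. We count \emph{rounds}: a round of width $r$ is the product of one $n\times n$ matrix with an $n\times r$ block. Our widths are polynomial in $1/\eps$ and $\log n$. A round takes one pass over the matrix and has logarithmic parallel depth. For a dense matrix and $r\le n^{0.321}$ it takes time $n^{2+o(1)}$ \cite{vxxz}, essentially the time needed to read the matrix.

Each iteration of our method, COSMA, calls $\nabla f$ and $\prox_g$ once, and
\[
\E F(X_k)-\min F=O\left(\frac{L\log n}{k^2}+\frac{\rho\sqrt{\log n}}{k}\right).
\]
Table~\ref{tab} lists the resulting numbers of rounds.

\begin{table}[h]
\centering\small
\begin{tabular}{|l||c|c|}\hline
 & Restarted inner loop & This paper\\\hline
Problem \eqref{eq:opt} with $g=0$, rounds & $\eps^{-1}$ & $\eps^{-3/4}$\\
Problem \eqref{eq:opt}, rounds & $\eps^{-3/2}$ & $\eps^{-1}$\\
Max-Cut relaxation, rounds & $\eps^{-3/2}$ \cite{jt} & $\eps^{-1}$\\
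Online eigenvector, products per trial & $T^{1/4}$ \cite{al,cdst} & $1$\\\hline
\end{tabular}
\caption{Costs for normalized problems, up to logarithmic factors.}\label{tab}
\end{table}

\paragraph{Applications.} Hazan, Kale and Warmuth \cite{hkw} asked whether the regret $O(\sqrt{T\log n})$ of matrix multiplicative weights can be attained in time $O(n^2)$ per trial. Theorem~\ref{thm:online} shows that Oja's rule with a random complex step attains it, in expectation, on every fixed sequence of losses. The rule uses each loss matrix once and stores one vector.

Theorem~\ref{thm:max} treats the max norm, which was the motivation for PRISMA. It gives a $1/k$ rate in which the dimension enters only through a logarithm, with logarithmically many sparse products per iteration. We also discuss robust PCA.

\paragraph{Our Approach.} The entropic mirror step on $\Delta_n$ needs the matrix $\exp(-A_1-\dots-A_t)$, where the $A_s$ are scaled gradients. A factored method computes $e^{-A_t}\cdots e^{-A_1}$ instead, and when the gradients do not commute this product can miss the minimizer completely. However, $e^{-zA_t}\cdots e^{-zA_1}$ is analytic in $z$, it is unitary for imaginary $z$, and its derivative at $0$ is $-\sum_sA_s$. By the maximum principle it must therefore grow at the correct rate for an average complex $z$. We turn this fact into the inequality on which mirror descent methods rest.

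\paragraph{Notation.} Throughout, $n\ge2$. We write $\|\cdot\|$ for the Euclidean and operator norms, $^*$ for the conjugate transpose, $\re$ for the entrywise real part, and $[u]=u/\|u\|$. If $u\in\C^n$ is a unit vector then $\re(uu^*)\in\Delta_n$. The notation $\Ot$ hides polylogarithmic factors. Arithmetic is exact.

\section{Mirror Steps with Complex Step Sizes}\label{sec:complex}

We use two known forms of the maximum principle. Let
\[
\nu(\tau)=\frac{\pi}{2(1+\cosh\pi\tau)},\qquad\tau\in\R .
\]
This is a logistic density, with $\E\tau^2=1/3$ and $\Pr(|\tau|>s)\le2e^{-\pi s}$.

\begin{lemma}[Corollary 3.3 in \cite{sbt}, for the operator norm]\label{lem:sbt}
For Hermitian matrices $H_1,\dots,H_k$,
\begin{equation}\label{eq:sbt}
\lambda_{\max}(H_1+\dots+H_k)\le\int_\R\log\big\|e^{(1+i\tau)H_k}\cdots e^{(1+i\tau)H_1}\big\|\,\nu(\tau)\,d\tau .
\end{equation}
\end{lemma}

The second is a consequence of Carleman's formula, and it applies to polynomial updates. It will be used in Section~\ref{sec:app}.

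\begin{lemma}\label{lem:carleman}
Let $p$ be a polynomial with $p(0)=1$ and $|p(i\tau)|\le e^{\kappa\tau^2}$ for $\tau\in[-1,1]$. Then
\[
\re p'(0)\le\frac2\pi\int_{-\pi/2}^{\pi/2}\log|p(e^{i\phi})|\cos\phi\,d\phi+\frac{4\kappa}{3\pi}.
\]
\end{lemma}
\begin{proof}
Let $q(z)=p(z)e^{\kappa z^2}$, so that $|q|\le1$ on $[-i,i]$. Fix $c>0$. Take the function $\max(\log|q|,-c)$ on the right half of the unit circle, extend it to be odd under $z\mapsto-\bar z$, and let $H$ be its Poisson integral. Then $H$ is bounded and vanishes on the imaginary diameter. By the maximum principle, $\log|q|\le H$ on the right half disc. Both sides vanish at $0$, so
\[
\re p'(0)=\re q'(0)\le\partial_xH(0)=\frac2\pi\int_{-\pi/2}^{\pi/2}\max\big(\log|q(e^{i\phi})|,-c\big)\cos\phi\,d\phi .
\]
Let $c\to\infty$ and use $\int_{-\pi/2}^{\pi/2}\cos2\phi\cos\phi\,d\phi=2/3$.
\end{proof}

We now define the object that replaces $\prox_h$. Let $A_1,\dots,A_k$ be real symmetric matrices with known bounds $\|A_t\|\le a_t$. Set
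\[
a=1+\max_ta_t,\qquad\delta=\frac1{10k},\qquad q_t=\big\lceil C\sqrt{1+a_t}\,\log^2(2nka)\big\rceil,
\]
where $C$ is a large absolute constant. A \emph{column} draws $\tau\sim\nu$ once and sets $z=1+i\tau$. It also draws independent uniform unit vectors $u_0,\zeta_1,\dots,\zeta_k\in\C^n$. Its update is
\begin{equation}\label{eq:column}
w_t=[u_{t-1}+\delta\zeta_t],\qquad u_t=\big[\,q_t\text{-step Lanczos approximation of }e^{-zA_t}w_t\,\big].
\end{equation}
The update takes $q_t$ products with $A_t$ and none with earlier matrices. Let
\[
Z_t=\E\re(u_tu_t^*)\in\Delta_n .
\]
This is a deterministic function of $A_1,\dots,A_t$.

\begin{lemma}[mirror inequality]\label{lem:mirror}
For every such sequence and every $X\in\Delta_n$,
\[
\sum_{t=1}^k\ip{A_t}{Z_t-X}\le\frac12\log n+1-\frac18\sum_{t=1}^k\|Z_t-Z_{t-1}\|_F^2 .
\]
\end{lemma}
\begin{proof}
Let $e$ be a unit vector and $\zeta$ a uniform unit vector. The variable $e^*\zeta$ is rotation invariant and $|e^*\zeta|^2$ has law $\mathrm{Beta}(1,n-1)$. Its density on $\C$ is thus at most $n/\pi$, so $\Pr(|c+e^*\zeta|\le s)\le ns^2$ for all $c\in\C$. It follows that
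\begin{equation}\label{eq:sphere}
\E\,|c+e^*\zeta|^{-1}\le2\sqrt n,\qquad\E\log|e^*\zeta|^2=-\sum_{j<n}\frac1j\ge-1-\log n .
\end{equation}
Let $r_t=\|e^{-zA_t}w_t\|$, let $v_t=e^{-zA_t}w_t/r_t$ be the exact update, and put $v_0=u_0$.

\emph{Step 1: the Lanczos error.} We claim that
\begin{equation}\label{eq:lanczos}
\E\|u_t-v_t\|\le\eps_0:=\delta^2/(a\sqrt n).
\end{equation}
Shifting $A_t$ by a multiple of $I$ does not change $\|u_t-v_t\|$. So assume in this step that its spectrum lies in $[0,2a_t]$ and that $A_te=0$ for a unit vector $e$. Let $\gamma$ be the least uniform error on $[0,2a_t]$ of a polynomial of degree below $q_t$ approximating $e^{-zx}$. The Lanczos error is at most $2\gamma$ \cite{saad}, and $r_t\ge|e^*w_t|$. Hence $\|u_t-v_t\|\le4\gamma/|e^*w_t|$. By \eqref{eq:sphere}, the expectation of this given $\tau$ is at most $16\gamma\sqrt n/\delta$.

To bound $\gamma$, put $x=a_t(1-\cos\theta)$ with $|\operatorname{Im}\theta|\le\sigma$. Then
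\[
|e^{-zx}|\le\exp\Big(a_t\big(\sqrt{1+|z|^2\sinh^2\sigma}-1\big)\Big)\le2
\quad\text{when}\quad\sinh\sigma=\frac1{|z|\sqrt{1+a_t}} .
\]
Bernstein's theorem \cite[Thm.~8.2]{tref} gives $\gamma\le4e^{-\sigma(q_t-1)}/\sigma$. If $|\tau|\le\pi^{-1}\log(8/\eps_0)$, our choice of $q_t$ makes $16\gamma\sqrt n/\delta\le\eps_0/2$. The remaining values of $\tau$ have probability at most $\eps_0/4$, and always $\|u_t-v_t\|\le2$. This proves \eqref{eq:lanczos}.

\emph{Step 2: one exact update.} Let $\mu$ and $\mu'$ be the spectral measures of $A_t$ at $w_t$ and at $v_t$. With $x=\lambda+\log r_t$ we have $d\mu'(\lambda)=e^{-2x}d\mu(\lambda)$. So the relative entropy $K_t=\mathrm{KL}(\mu'\|\mu)$ satisfies
\begin{equation}\label{eq:kl}
v_t^*A_tv_t=-\log r_t-\tfrac12K_t .
\end{equation}
Note that $|e^{-zx}-1|=|z\int_0^xe^{-zs}ds|\le|z|\,|e^{-x}-1|$. Since relative entropy dominates the squared Hellinger distance,
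\[
\|r_t^{-i\tau}v_t-w_t\|^2=\int|e^{-zx}-1|^2d\mu\le|z|^2\int(e^{-x}-1)^2d\mu\le|z|^2K_t .
\]
For unit vectors, $\|vv^*-ww^*\|_F\le\sqrt2\|v-w\|$. Also $\|w_t-u_{t-1}\|\le2\delta$ and $\E|z|^2=4/3$. Cauchy--Schwarz and \eqref{eq:lanczos} therefore give $\|Z_t-Z_{t-1}\|_F\le(\frac83\E K_t)^{1/2}+5\delta$, and so
\begin{equation}\label{eq:move}
\|Z_t-Z_{t-1}\|_F^2\le4\,\E K_t+75\delta^2 .
\end{equation}

\emph{Step 3: total growth.} Given $\tau$, let $y$ be a top left singular vector of $M=e^{-zA_k}\cdots e^{-zA_1}$. Define the linear functionals $\ell_t(u)=y^*e^{-zA_k}\cdots e^{-zA_{t+1}}u$. Then
\[
\|\ell_0\|=\|M\|,\qquad|\ell_k(v_k)|\le1,\qquad\ell_{t-1}(w_t)=r_t\,\ell_t(v_t).
\]
For a functional $\ell$ of norm one and any vectors $u,v$, Jensen's formula applied to the phase of $\zeta$ gives
\[
\E\log|\ell(u+\delta\zeta)|=\E\log\max\big(|\ell(u)|,\delta|\ell(\zeta)|\big)\ge\log|\ell(v)|-\E\frac{\|u-v\|}{\delta|\ell(\zeta)|}.
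\]
Apply this to $\ell_{t-1}/\|\ell_{t-1}\|$, $u_{t-1}$ and $v_{t-1}$. By \eqref{eq:sphere} and \eqref{eq:lanczos}, the last term is at most $2\delta$ in expectation. Normalizing $w_t$ costs at most $\log(1+\delta)\le\delta$. Hence
\[
\E\log r_t+\E\log|\ell_t(v_t)|\ge\E\log|\ell_{t-1}(v_{t-1})|-3\delta .
\]
Summing over $t$, and using \eqref{eq:sphere} and Lemma~\ref{lem:sbt}, we get
\[
\sum_t\E\log r_t\ge\E\log|\ell_0(u_0)|-3k\delta\ge-\lambda_{\min}\Big(\sum_tA_t\Big)-\frac{1+\log n}2-3k\delta .
\]

Finally, $\ip{A_t}{Z_t}\le\E\,v_t^*A_tv_t+2\delta^2$ by \eqref{eq:lanczos}. Combine this with \eqref{eq:kl}, \eqref{eq:move} and the last display. The error terms add up to at most $3k\delta+12k\delta^2\le1/2$.
\end{proof}

\paragraph{Relation to Matrix Multiplicative Weights.} Up to constants, Lemma~\ref{lem:mirror} is the inequality satisfied by the entropic iterates $Z_t\propto\exp(-\sum_{s\le t}A_s)$. Sampling from that matrix takes $\Ot(\|\sum_{s\le t}A_s\|^{1/2})$ products, while advancing a column takes $\Ot(1+\|A_t\|^{1/2})$.

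The imaginary part cannot be dropped. Take traceless symmetric $2\times2$ matrices $H_1,H_2$ that do not commute, and let $H_3=-\frac12\log(e^{H_2}e^{2H_1}e^{H_2})$. Then $e^{H_3}e^{H_2}e^{H_1}$ is orthogonal. The sum $H_1+H_2+H_3$ is traceless, and it is nonzero because the Golden--Thompson inequality is strict for noncommuting matrices. If the triple is repeated, the left side of \eqref{eq:sbt} grows linearly, while the logarithm on the right stays zero at $\tau=0$.

\section{COmplex Step Mirror Algorithm}\label{sec:alg}

COSMA is stated as Algorithm~\ref{alg}. It smooths $g$ by its Moreau envelope, as in \cite{nesterov,prisma}, and runs the accelerated scheme of Auslender and Teboulle \cite{at} with columns in place of mirror steps. All columns are driven by the same gradients. Each column is read once and then retired, so the gradients are independent of the columns that remain.

\begin{algorithm}[t]
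\caption{COSMA}\label{alg}
\begin{algorithmic}
\STATE {\bf Parameters}~ $k$, $\beta>0$, and $G\ge\rho+\max_{X\in\Delta_n}\|\nabla f(X)\|$
\STATE {\bf Initialize}~ batches $0,\dots,k$ of $k$ independent columns each, $L_\beta=L+1/\beta$
\STATE $X_0=\hat Z_0\leftarrow$ average of $\re(uu^*)$ over batch $0$
\FOR{$t=1,\dots,k$}
\STATE $\theta_t\leftarrow2/(t+1)$,\quad $\alpha_t\leftarrow t/(32L_\beta)$
\STATE $Y_t\leftarrow(1-\theta_t)X_{t-1}+\theta_t\hat Z_{t-1}$
\STATE $A_t\leftarrow\alpha_t\big(\nabla f(Y_t)+(Y_t-\prox_g(Y_t,\beta))/\beta\big)$
\STATE update the columns of batches $t,\dots,k$ by \eqref{eq:column}, with $a_t=\alpha_tG$
\STATE $\hat Z_t\leftarrow$ average of $\re(uu^*)$ over batch $t$
\STATE $X_t\leftarrow(1-\theta_t)X_{t-1}+\theta_t\hat Z_t$
\ENDFOR
\end{algorithmic}
\end{algorithm}

\begin{theorem}\label{thm:main}
Let $\Lambda=3+\log n$. Algorithm~\ref{alg} returns $X_k\in\Delta_n$ of rank at most $2k^2$, in factored form, and for every $X^\star\in\Delta_n$
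\[
\E F(X_k)-F(X^\star)\le\frac{32\Lambda\,(L+1/\beta)}{k^2}+\frac{\beta\rho^2}2 .
\]
Iteration $t$ uses $\Ot(\sqrt{1+\alpha_tG})$ rounds of width at most $k^2$.
\end{theorem}

Balancing the two terms that contain $\beta$ gives the rate stated in the introduction. When $g=0$ we read $1/\beta$ and $\beta\rho^2$ as zero.

\begin{corollary}\label{cor:rate}
With $\beta=8\sqrt\Lambda/(\rho k)$,
\[
\E F(X_k)-\min F\le\frac{32\Lambda L}{k^2}+\frac{8\rho\sqrt\Lambda}{k}.
\]
\end{corollary}

\begin{corollary}\label{cor:rounds}
For $0<\eps\le L+\rho$, COSMA reaches expected error $\eps$ with $k=\Ot(\sqrt{L/\eps}+\rho/\eps)$ iterations and $\Ot(k+\sqrt{kG/\eps})$ rounds. If $L,\rho,G=O(1)$, this is $\Ot(\eps^{-1})$ rounds, and $\Ot(\eps^{-3/4})$ rounds when $g=0$.
\end{corollary}
\begin{proof}
Take $k=\lceil8\sqrt{\Lambda L/\eps}+16\rho\sqrt\Lambda/\eps\rceil$ in Corollary~\ref{cor:rate}. Then $\sum_t\alpha_t=\Ot(k^2/(L+\rho k))=\Ot(1/\eps)$. By Cauchy--Schwarz, $\sum_t\sqrt{1+\alpha_tG}\le k+(kG\sum_t\alpha_t)^{1/2}$.
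\end{proof}

In particular, for dense problems with $k\le n^{0.16}$, the time spent outside the oracles for $f$ and $g$ is $n^{2+o(1)}\eps^{-1}$, and $n^{2+o(1)}\eps^{-3/4}$ when $g=0$.

The proof of the theorem needs one more standard fact.

\begin{lemma}[Lemmas 2.1 and 2.2 in \cite{prisma}]\label{lem:moreau}
The function $g_\beta(X)=\min_U\{g(U)+\|X-U\|_F^2/(2\beta)\}$ is convex and $\frac1\beta$-smooth. Its gradient is $(X-\prox_g(X,\beta))/\beta$, and $g_\beta\le g\le g_\beta+\beta\rho^2/2$.
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $\varphi=f+g_\beta$, which is $L_\beta$-smooth. The gradient of $g_\beta$ is a subgradient of $g$ at the proximal point, so $A_t=\alpha_t\nabla\varphi(Y_t)$ has norm at most $\alpha_tG$. The Lanczos processes of all columns advance together, which gives the count of rounds. The rank bound holds because $\theta_1=1$ and each $\hat Z_t$ has rank at most $2k$.

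We have $X_t-Y_t=\theta_t(\hat Z_t-\hat Z_{t-1})$. Smoothness and then convexity give
\begin{align*}
\varphi(X_t)&\le\varphi(Y_t)+\ip{\nabla\varphi(Y_t)}{X_t-Y_t}+\tfrac12L_\beta\theta_t^2\|\hat Z_t-\hat Z_{t-1}\|_F^2\\
&\le(1-\theta_t)\varphi(X_{t-1})+\theta_t\varphi(X^\star)+\theta_t\ip{\nabla\varphi(Y_t)}{\hat Z_t-X^\star}\\
&\qquad+\tfrac12L_\beta\theta_t^2\|\hat Z_t-\hat Z_{t-1}\|_F^2 .
\end{align*}
Let $\Gamma_t=t(t+1)/(64L_\beta)$. Then $\Gamma_t(1-\theta_t)=\Gamma_{t-1}$, $\Gamma_t\theta_t=\alpha_t$ and $\Gamma_tL_\beta\theta_t^2\le1/16$. Multiplying by $\Gamma_t$ and summing,
\begin{equation}\label{eq:acc}
\Gamma_k\big(\varphi(X_k)-\varphi(X^\star)\big)\le\sum_t\ip{A_t}{\hat Z_t-X^\star}+\frac1{32}\sum_t\|\hat Z_t-\hat Z_{t-1}\|_F^2 .
\end{equation}

Let $Z_t$ be the function of $A_1,\dots,A_t$ defined in Section~\ref{sec:complex}. These matrices are determined by the randomness of batches $0,\dots,t-1$. Conditionally on that randomness, $\hat Z_t$ is an average of $k$ independent matrices with mean $Z_t$ and Frobenius norm at most $1$. Therefore
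\[
\E\ip{A_t}{\hat Z_t}=\E\ip{A_t}{Z_t},\qquad\E\|\hat Z_t-\hat Z_{t-1}\|_F^2\le3\,\E\|Z_t-Z_{t-1}\|_F^2+\frac6k .
\]
Lemma~\ref{lem:mirror} holds for every sequence, hence for the realized one. Since $3/32\le1/8$, the right side of \eqref{eq:acc} has expectation at most $\frac12\log n+1+\frac3{16}\le\Lambda/2$. Divide by $\Gamma_k$ and apply Lemma~\ref{lem:moreau}.
\end{proof}

\subsection*{Relation to Prior Work}

Conditional gradient methods \cite{hazan,js} solve the smooth case with $O(1/\eps)$ eigenvector computations, that is, with $\Ot(\eps^{-3/2})$ rounds of width one. COSMA needs the square root of this number of rounds. Its total number of single matrix--vector products, $\Ot(\eps^{-7/4})$, is larger. The gain is therefore in passes, in parallel depth, and in time on dense inputs.

A second line of work sketches the entropic iterate with random vectors \cite{ak,bbn,al,cdst,lp,jt}, and it underlies recent solvers such as \cite{bdgv}. From Carmon et al.\ \cite{cdst} we take the idea of analyzing the expectation of a normalized rank-one sketch. All of these methods evaluate a function of the \emph{cumulative} gradient afresh. Doing the same inside Algorithm~\ref{alg} would cost $\Ot(k\sqrt{G/\eps})$ rounds, which gives the first two baseline entries of Table~\ref{tab}. We know of no better bounds at comparable width.

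Factored methods \cite{bm,lee} have guarantees based on second order critical points \cite{bvb,mmmo}, which do not give the rates of convex methods. COSMA shares their basic operation. It differs from them in the complex step and in the retirement of columns, and our results do not cover plain gradient descent on a factorization.

Lemma~\ref{lem:sbt} is due to Sutter, Berta and Tomamichel. Garg et al.\ \cite{glss} proved a half disc variant and used it for matrix concentration. To our knowledge, these inequalities have not been used before to choose the step size of an algorithm.

\section{Applications}\label{sec:app}

\subsection{Online PCA}

In trial $t=1,\dots,T$ the learner chooses a matrix $W_t$ with $0\preceq W_t\preceq I$ and trace $r$, that is, a mixture of rank $r$ projections \cite{wk}. It then sees a symmetric matrix $L_t$ and pays $\ip{L_t}{W_t}$. For $r=1$ and $\|L_t\|\le1$, matrix multiplicative weights has regret $O(\sqrt{T\log n})$ and needs a decomposition in each trial. Following the perturbed leader loses a power of $n$ in the regret \cite{ghm}. The methods of \cite{al,cdst} keep the regret, up to logarithms, with $\Ot(T^{1/4})$ products per trial with the sum of all past losses. Oja's rule \cite{oja} with a real step has been analyzed under distributional assumptions \cite{al,garber}.

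Our learner is the following. Draw $\phi\in(-\pi/2,\pi/2)$ once, with density $\frac2\pi\cos^2\phi$, and draw a uniform $U_1\in\C^{n\times r}$ with orthonormal columns. Then let
\begin{equation}\label{eq:oja}
W_t=\re(U_tU_t^*),\qquad U_{t+1}=\text{an orthonormal basis of }(I-\eta e^{i\phi}L_t)U_t .
\end{equation}
A trial takes $r$ products of $L_t$ with a complex vector and $O(nr^2)$ further operations. The memory is $O(nr)$.

\begin{theorem}\label{thm:online}
Let $L_1,\dots,L_T$ be any fixed real symmetric matrices such that the $r$ largest eigenvalues of each $L_t^2$ sum to at most $\sigma^2$. Put $\Theta=r(2+\log(n/r))$ and $\eta=\sqrt{3\Theta/(4\sigma^2T)}$. Then for every rank $r$ orthogonal projection $P$,
\[
\E\sum_{t=1}^T\ip{L_t}{W_t-P}\le\frac8{\pi\sqrt3}\,\sigma\sqrt{\Theta T}\le1.48\,\sigma\sqrt{\Theta T}.
\]
\end{theorem}

For $r=1$ and $\|L_t\|\le1$ the bound is $1.48\sqrt{T(2+\log n)}$. Even for diagonal losses, no algorithm does better than $(1-o(1))\sqrt{2T\log n}$ as $T$ and then $n$ tend to infinity \cite[Section~3.7]{cbl}.

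\begin{proof}
Write $P=VV^\top$ with $V^\top V=I$. Define
\[
M(z)=(I-\eta zL_T)\cdots(I-\eta zL_1),\qquad p(z)=\det\big(V^\top M(z)V\big).
\]
Then $p(0)=1$ and $p'(0)=-\eta\sum_t\ip{L_t}P$. Let $\vol(U)=\det(U^*U)^{1/2}$ for an $n\times r$ matrix $U$. The factor $I-i\tau\eta L_t$ multiplies $\vol$ by at most the product of its $r$ largest singular values, which is at most $e^{\tau^2\eta^2\sigma^2/2}$. So Lemma~\ref{lem:carleman} applies with $\kappa=\eta^2\sigma^2T/2$.

Fix $\phi\ne0$ and write $M=M(e^{i\phi})$, which is invertible. Since $\det(I+B)\le e^{\tr B}$ when $I+B\succeq0$,
\[
\vol\big((I-\eta e^{i\phi}L_t)U_t\big)^2\le\exp\big(-2\eta\cos\phi\,\ip{L_t}{W_t}+\eta^2\sigma^2\big).
\]
Multiplying over $t$ gives
\begin{equation}\label{eq:up}
\log\vol(MU_1)\le-\eta\cos\phi\sum_t\ip{L_t}{W_t}+\kappa .
\end{equation}

For a lower bound, let $Q$ be an orthonormal basis of the range of $M^*V$. Then
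\[
\vol(MU_1)\ge|\det(V^\top MU_1)|=\vol(M^*V)\,|\det(Q^*U_1)|\ge|p(e^{i\phi})|\,|\det(Q^*U_1)| .
\]
We may generate $U_1$ by orthonormalizing a standard complex Gaussian matrix $\Xi$, so that $|\det(Q^*U_1)|=|\det(Q^*\Xi)|/\vol(\Xi)$. By Gram--Schmidt, the squares of the numerator and the denominator are products of Gamma variables with shapes $1,\dots,r$ and $n-r+1,\dots,n$ respectively. The expected logarithm of a Gamma variable of shape $j$ lies in $[\log j-1,\log j]$. Hence
\[
\E\log|\det(Q^*U_1)|^2\ge\log r!-r-r\log n\ge-\Theta .
\]
Together with \eqref{eq:up}, this gives
\[
\log|p(e^{i\phi})|\le-\eta\cos\phi\ \E\Big[\sum_t\ip{L_t}{W_t}\,\Big|\,\phi\Big]+\kappa+\frac\Theta2 .
\]
Insert this in Lemma~\ref{lem:carleman}. The weight $\frac2\pi\cos\phi$ has total mass $4/\pi$, and $\frac2\pi\cos^2\phi$ is the density of $\phi$. We obtain
\[
\eta\,\E\sum_t\ip{L_t}{W_t-P}\le\frac{2\Theta}\pi+\frac{16\kappa}{3\pi}=\frac{2\Theta}\pi+\frac{8\eta^2\sigma^2T}{3\pi},
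\]
and the choice of $\eta$ gives the claim.
\end{proof}

If the losses may depend on past predictions, run $T$ independent copies of \eqref{eq:oja} and play copy $t$ in trial $t$. Conditioning as in the proof of Theorem~\ref{thm:main} gives the same bound, with one round of width $rT$ per trial.

\subsection{Max Norm Matrix Completion}\label{sec:max}

A matrix has max norm at most $1$ exactly when it is the off-diagonal block of an element of $\mathcal E=\{X\succeq0:X_{ii}=1\text{ for all }i\}$. We therefore consider
\begin{equation}\label{eq:max}
\min_{X\in\mathcal E}\ f(X)=\sum_{i\ne j}w_{ij}\,\ell_{ij}(X_{ij}).
\end{equation}
The weights $w_{ij}=w_{ji}\ge0$ sum to $1$, and $m$ of them are nonzero. The losses $\ell_{ij}=\ell_{ji}$ are convex, $1$-Lipschitz and $L$-smooth on $\R$, with $L\ge1$. We may assume that $d_i=\sum_{j\ne i}w_{ij}>0$ for all $i$.

\begin{theorem}\label{thm:max}
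For every $k\ge2$, the algorithm below returns $X\in\mathcal E$ of rank at most $k$, in factored form, with
\[
\E f(X)-\min_{\mathcal E}f=O\left(\frac{L\log(nk)}k\right).
\]
It has $k$ iterations. Each uses $O(\log k)$ rounds of width $\Ot(k^2)$ with a matrix that has at most $m+n$ nonzero entries.
\end{theorem}

For matrix completion with $\|W\|_{\max}\le R$ and observations $|M_{ij}|\le R$, take $\ell_{ij}(x)=(x-M_{ij}/R)^2/4$ on $[-1,1]$ and continue it linearly. The excess mean squared error on the observed entries is then $O(R^2\log(nk)/k)$, for every sampling pattern. The corresponding bound for PRISMA contains $\|X^\star\|_F$, which can be of order $n$.

With $\ell_{ij}(x)=x$, problem \eqref{eq:max} is the Max-Cut relaxation. We obtain a $(1-\eps)$-approximate solution, in expectation, in parallel depth $\Ot(1/\eps)$ and work $\Ot(m/\eps^3)$. On dense graphs the time is $n^{2+o(1)}/\eps$ for $\eps\ge n^{-0.16}$. The methods of \cite{lp,jt} have work $\Ot(m/\eps^{3.5})$, and the shallower one \cite{jt} uses $\Ot(\eps^{-3/2})$ rounds. We have not tried to minimize the total work or the constants.

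The proof needs Gaussian samples, so we use unnormalized columns and a fixed list of step sizes. Let $q=\lceil\log_2k\rceil+2$, and let $E$ be the Taylor polynomial of $e^x$ of degree $q$. Let $z_1,\dots,z_N$ consist of the $qk+1$ Chebyshev nodes on each of the segments $[i,1]$ and $[-i,1]$. Given $\eta>0$ and real symmetric matrices $S_t$ with $\eta\|S_t\|\le1$, define $M_0(z)=I$ and
\begin{align*}
M_t(z)&=\tfrac k{k+1}\,E(-z\eta S_t/2)\,M_{t-1}(z),\\
R_t&=\frac1{Nn}\sum_{j=1}^N(\re z_j)\,\re\big(M_{t-1}(z_j)M_{t-1}(z_j)^*\big).
\end{align*}
If $\xi_1,\dots,\xi_N$ are independent standard complex Gaussian vectors, then
\[
\re\sum_j\sqrt{2\re z_j/(Nn)}\;M_{t-1}(z_j)\xi_j\ \sim\ \mathcal N(0,R_t).
\]
So one sample uses $N$ columns $M_{t-1}(z_j)\xi_j$, and all unused columns advance together in $q$ rounds.

\begin{lemma}\label{lem:linear}
$\displaystyle\sum_{t=1}^k\ip{S_t-\eta S_t^2}{R_t}\le\lambda_{\min}\Big(\sum_{t=1}^kS_t\Big)+\frac{O(\log nk)}\eta$.
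\end{lemma}
\begin{proof}
For complex $|x|\le1/2$ we have $|E(x)-e^x|\le|x|^{q+1}$, and hence
\begin{equation}\label{eq:taylor}
|E(x)|\le|e^x|\,(1+|x|^2/k).
\end{equation}
For an eigenvalue $s$ of $S_t$ and a node $z$, it follows that
\[
\big|\tfrac k{k+1}E(-z\eta s/2)\big|^2\le e^{-\eta s\re z}\le1-\eta(\re z)(s-\eta s^2).
\]
So $\Phi_t=\frac1{Nn}\sum_j\|M_t(z_j)\|_F^2$ satisfies $\Phi_t\le\Phi_{t-1}-\eta\ip{S_t-\eta S_t^2}{R_t}$. Since $\Phi_0=1$,
\begin{equation}\label{eq:mass}
\eta\sum_t\ip{S_t-\eta S_t^2}{R_t}\le1-\Phi_k .
\end{equation}

Let $x$ be a unit eigenvector for $\lambda=\lambda_{\min}(\sum_tS_t)$, and let $p(z)=(1+\frac1k)^kx^\top M_k(z)x$. This polynomial has degree at most $qk$, with $p(0)=1$ and $p'(0)=-\eta\lambda/2$. By \eqref{eq:taylor}, $|p(i\tau)|\le e^{\tau^2}$ for $\tau\in[-1,1]$.

At the nodes, $|p|\le e\sqrt{Nn\Phi_k}$. On either segment, each of the $N/2$ Chebyshev coefficients of $p$ is at most twice this bound, by discrete orthogonality. Thus $|p|\le eN\sqrt{Nn(1+\Phi_k)}$ on the boundary of the triangle with vertices $\pm i$ and $1$, and hence inside it. The triangle contains the right half disc of radius $1/2$. Lemma~\ref{lem:carleman}, applied to $p(z/2)$, gives
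\[
-\eta\lambda\le O(\log nk)+\tfrac8\pi\log(1+\Phi_k).
\]
Add this to \eqref{eq:mass}, and note that $\frac8\pi\log(1+\Phi)-\Phi$ is bounded above.
\end{proof}

\paragraph{The algorithm.} Let $D=\Diag(d)$. Let $\psi$ be the Moreau envelope of $|\cdot|$ with parameter $1/L$, so that $\psi(x)\ge\frac12\min(Lx^2,|x|)$. Add to $f$ the diagonal terms with $w_{ii}=d_i$ and $\ell_{ii}(x)=\psi(x-1)$. This changes neither $f$ nor $\nabla f$ on $\mathcal E$, and row $i$ of $w$ now sums to $2d_i$.

Set $K=121$, $\eta=10^{-7}/L$, $\bar X_0=0$ and $\omega=0\in\R^n$. Write $P_t=D^{-1/2}R_tD^{-1/2}$ and $p_i=(P_t)_{ii}$. Iteration $t$ is as follows.
\begin{enumerate}
\item Let $\hat p_i$ be the mean square of coordinate $i$ over $O(\log nk)$ fresh samples from $\mathcal N(0,P_t)$. If $\hat p_i>4$, set $y_i=K$. If $\hat p_i<1/4$, set $y_i=-K$. Otherwise call $i$ \emph{active} and set $y_i=\omega_i$.
\item Let $S_t=D^{-1/2}\nabla f(\bar X_{t-1})D^{-1/2}+\Diag(y)$. Note that $\|S_t\|\le K+2$.
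\item Draw a fresh $v\sim\mathcal N(0,P_t)$, and let $\tilde v$ be $v$ with its inactive coordinates set to zero. Put $\bar X_t=(1-\frac1t)\bar X_{t-1}+\frac1t\tilde v\tilde v^\top$.
\item Let $s=D^{-1/2}S_tD^{1/2}v$. For active $i$, put $\gamma_i=1-v_i^2+2\eta v_is_i$, and replace $\omega_i$ by $\omega_i-4\gamma_i/(\eta t)$ clipped to $[-1,1]$.
\end{enumerate}
Only the entries of $\bar X_t$ on the support of $w$ are formed. At the end $\bar X_k=VV^\top$, where $V$ has the $k$ columns $\tilde v/\sqrt k$. Let $V'$ be $V$ with its rows normalized, a zero row being replaced by any unit vector. The output is $X=V'V'^\top$.

Step 4 is online gradient descent with steps of order $1/t$, as in \cite{hak}. The strong convexity that such steps require comes from the term $\eta S_t^2$ in Lemma~\ref{lem:linear}. This is in the spirit of Fletcher's least squares multipliers \cite{fletcher}.

\begin{proof}[Proof of Theorem~\ref{thm:max}]
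The algorithm uses $O(k\log nk)$ samples of $N=O(k\log k)$ columns each, which gives the width.

By a chi-square tail bound, with probability at least $1-1/k$ all the $\hat p_i$ are within a factor $2$ of $p_i$. In the analysis we replace any estimate that fails by $p_i$. This changes $\E f(X)$ by at most $2/k$. Now active coordinates have $p_i\in[\frac18,8]$. Inactive coordinates have $|p_i-1|\ge(1+p_i)/3$, and their $y_i$ has the sign of $p_i-1$. Put
\[
\mu_t=\sum_{i\text{ inactive}}d_i(1+p_i).
\]

\emph{Optimality conditions.} Let $X^\star$ be a minimizer and $R^\star=D^{1/2}X^\star D^{1/2}\in\Delta_n$. Since $I$ is strictly feasible, there is a vector $y^\star$ such that
\[
S^\star=D^{-1/2}\nabla f(X^\star)D^{-1/2}+\Diag(y^\star)\succeq0,\qquad S^\star R^\star=0 .
\]
The diagonal of the second relation reads $d_iy_i^\star=-(\nabla f(X^\star)X^\star)_{ii}$. So $|y_i^\star|\le1$ and $\|S^\star\|\le2$.

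Let $B(Y)=f(Y)-f(X^\star)-\ip{\nabla f(X^\star)}{Y-X^\star}$. With $\omega$ taken after iteration $t$, define
\begin{align*}
\Psi_t&=tB(\bar X_t)+\frac{\eta t}8\sum_id_i(\omega_i-y_i^\star)^2,\\
J_t&=\ip{S_t}{R^\star-R_t}+\eta\ip{S_t^2}{R_t}.
\end{align*}
We will prove that
\begin{equation}\label{eq:drift}
\E[J_t+\Psi_t-\Psi_{t-1}]\le-\E\big[\tfrac12\ip{S^\star}{R_t}+\mu_t\big]+O(L/t).
\end{equation}

\emph{Expanding $J_t$.} Write $\ip UV_w=\sum_{i,j}w_{ij}U_{ij}V_{ij}$, and let $\E_v$ denote expectation over the sample in step 3. Define
\[
b_{ij}=\ell_{ij}'((\bar X_{t-1})_{ij})-\ell_{ij}'(X^\star_{ij})\in[-2,2],\qquad c=y-y^\star .
\]
Then $S_t=S^\star+Q+\Diag(c)$, where $Q_{ij}=w_{ij}b_{ij}/\sqrt{d_id_j}$. With $e=D^{-1/2}(S^\star+Q)D^{1/2}v$ we have $s_i=e_i+c_iv_i$, and
\begin{equation}\label{eq:J}
J_t=-\ip{S^\star}{R_t}+\ip b{X^\star-P_t}_w+\sum_id_i\,\E_v\big[c_i(1-v_i^2)+\eta s_i^2\big].
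\end{equation}

\emph{The first part of $\Psi_t$.} The function $B$ is convex and $L$-smooth for $\|\cdot\|_w$, and it vanishes at $X^\star$. Hence $B(\bar X_{t-1})+\ip b{X^\star-\bar X_{t-1}}_w\le-\|b\|_w^2/(2L)$. Combining this with the descent lemma for the step from $\bar X_{t-1}$ to $\bar X_t$,
\begin{equation}\label{eq:fw}
\begin{split}
tB(\bar X_t)-(t-1)B(\bar X_{t-1})\le{}&\ip b{\tilde v\tilde v^\top-X^\star}_w-\frac{\|b\|_w^2}{2L}\\
&+\frac L{2t}\|\tilde v\tilde v^\top-\bar X_{t-1}\|_w^2 .
\end{split}
\end{equation}
In every iteration $\E\tilde v_i^2\tilde v_j^2\le192$, so the last term has expectation $O(L/t)$. Using $|(P_t)_{ij}|\le(p_i+p_j)/2$ and the symmetry of $w$,
\begin{equation}\label{eq:trunc}
\ip b{\E_v\tilde v\tilde v^\top-P_t}_w\le2\sum_{i\text{ or }j\text{ inactive}}w_{ij}\,p_i\le32\mu_t .
\end{equation}

\emph{The second part of $\Psi_t$.} We omit the factor $d_i$. For active $i$, the term of $\Psi_t$ grows by at most $\eta c_i^2/8-c_i\gamma_i+2\gamma_i^2/(\eta t)$. Add the bracket in \eqref{eq:J}, and use $s_i^2-2c_iv_is_i=e_i^2-c_i^2v_i^2$ and $p_i\ge1/8$. The expected total is at most
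\[
\eta\,\E_ve_i^2+\frac2{\eta t}\E_v\gamma_i^2 .
\]
For inactive $i$, the term grows by at most $\eta/2$. Here $c_i(1-p_i)\le-40(1+p_i)$ and $s_i^2\le2e_i^2+2(K+1)^2v_i^2$. So the expected total is at most
\[
2\eta\,\E_ve_i^2-39(1+p_i).
\]

It remains to bound the sums of $e_i^2$ and $\gamma_i^2$. By Cauchy--Schwarz, $(QD^{1/2}v)_i^2\le2\sum_jw_{ij}b_{ij}^2v_j^2$. Hence $\ip{Q^2}{R_t}\le16\|b\|_w^2+16\mu_t$. Since $(S^\star)^2\preceq2S^\star$,
\[
\sum_id_i\E_ve_i^2\le4\ip{S^\star}{R_t}+32\|b\|_w^2+32\mu_t .
\]
For centered jointly Gaussian variables, $\E_vv_i^2s_i^2\le3p_i\E_vs_i^2$. Moreover $\sum_id_i\E_vs_i^2\le\|S_t\|^2\tr R_t\le(K+2)^2(8+\mu_t)$. Therefore
\[
\frac2{\eta t}\sum_{i\text{ active}}d_i\E_v\gamma_i^2\le O(L/t)+384\eta(K+2)^2\mu_t\le O(L/t)+\mu_t .
\]

Add these estimates to \eqref{eq:J}--\eqref{eq:trunc}. The coefficients of $\ip{S^\star}{R_t}$, $\|b\|_w^2$ and $\mu_t$ are $-1+8\eta$, $-\frac1{2L}+64\eta$ and $-6+64\eta$. This proves \eqref{eq:drift}.

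By Lemma~\ref{lem:linear}, $\sum_tJ_t\ge-O(L\log nk)$ on every run. Summing \eqref{eq:drift} thus gives
\begin{equation}\label{eq:small}
\E B(\bar X_k)+\frac1k\sum_t\E\big[\ip{S^\star}{R_t}+\mu_t\big]=O\left(\frac{L\log nk}k\right).
\end{equation}

\emph{Normalizing the rows.} Let $x_i=(\bar X_k)_{ii}$. The diagonal terms of $B$ show that $\sum_id_i\psi(x_i-1)\le B(\bar X_k)$. Since $X\in\mathcal E$, the optimality conditions give
\[
f(X)-f(X^\star)=\|(S^\star)^{1/2}D^{1/2}V'\|_F^2+B(X).
\]
Write $V'$ as the sum of three matrices: the one with columns $v/\sqrt k$, the one with columns $(\tilde v-v)/\sqrt k$, and $V'-V$. The first term then has expectation at most
\[
\frac3k\sum_t\E\big[\ip{S^\star}{R_t}+2\mu_t\big]+6\,\E\sum_id_i(\sqrt{x_i}-1)^2,
\]
and $(\sqrt x-1)^2\le2\psi(x-1)$.

For the second term, write $B(Y)=\sum w_{ij}B_{ij}(Y_{ij})$. Each $B_{ij}$ is nonnegative, $L$-smooth and $2$-Lipschitz, so
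\[
B_{ij}(x+u)\le2B_{ij}(x)+\min(Lu^2,2|u|)\le2B_{ij}(x)+4\psi(u).
\]
Since $(\bar X_k)_{ij}=\sqrt{x_ix_j}\,X_{ij}$, we have $|X_{ij}-(\bar X_k)_{ij}|\le\max(|x_i-1|,|x_j-1|)$. Hence $B(X)=O(B(\bar X_k))$. The theorem now follows from \eqref{eq:small}.
\end{proof}

\subsection{Robust PCA}

Consider minimizing $\|W\|_{\rm tr}+\lambda\|M-W\|_1$ over $W\in\R^{n_1\times n_2}$, with $\lambda\sqrt{n_1n_2}\ge1$. Suppose that $R$ bounds the trace norm of a minimizer. Let $n=n_1+n_2+1$, split $X\in\Delta_n$ into blocks of these sizes, and put
\[
f(X)=R(\tr X_{11}+\tr X_{22}),\qquad g(X)=\lambda\|M-2RX_{12}\|_1 .
\]
The semidefinite representation of the trace norm shows that this is an equivalent problem of the form \eqref{eq:opt}, with $W=2RX_{12}$. Here $L=0$, $\rho=\lambda R\sqrt{2n_1n_2}$, we may take $G=2\rho$, and $\prox_g$ is soft thresholding.

By Corollary~\ref{cor:rate} the expected error is $O(\lambda R\sqrt{n_1n_2\log n}/k)$. Each iteration takes $\Ot(1)$ rounds, hence time $n^{2+o(1)}$ when $k\le n^{0.16}$. PRISMA has this rate with the Frobenius norm of the minimizer in place of $R$, and it computes an SVD in each iteration.

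\section{Discussion and Future Work}

Complex step sizes let a product of factors, each built from a single gradient, do the work of the exponential of their sum. In online eigenvector prediction this gives optimal regret at the cost of reading the input. In optimization it removes the restarted inner loop and keeps the accelerated and smoothed rates.

The results have limits. The guarantees hold in expectation, and the single-vector learner needs losses that do not depend on its randomness. The optimization methods carry $\Ot(k^2)$ columns, so they are useful only when $k^2$ is small compared with $n$. They also need the horizon $k$, or a doubling schedule. We have not run experiments.

Two questions remain open. We do not know whether $\eps^{-3/4}$ rounds are necessary for smooth problems; linear objectives need only $\Ot(\eps^{-1/2})$. We also do not know whether columns must be retired. If they need not be, then gradient descent on a fixed low rank factorization, with complex steps, would converge at the rates of convex methods.

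\end{document}
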